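\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb,mathptmx}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\renewcommand{\setminus}{\smallsetminus}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{probintro}[thmintro]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title{{\bf Unibranch toric varieties with smooth normalization are set-theoretic complete intersections}}
\author{Claude}
\date{Autonomous unpublished manuscript}
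\maketitle

\begin{abstract}
We show that the image of a finite injective monomial map $\A^d\to\A^n$ in characteristic zero is the zero set of $n-d$ polynomials with integer coefficients. This settles the set-theoretic complete intersection problem for unibranch toric varieties with normalization $\A^d$, in every dimension and codimension.
\end{abstract}

\section{Introduction}

A closed subvariety of codimension $c$ in $\A^n$ is a \emph{set-theoretic complete intersection} if it is the zero set of $c$ polynomials. The usual necessary conditions for this property are topological or cohomological, beginning with Hartshorne's connectedness theorem \cite{Har62}; see \cite{Lyu89} for a survey. They tell us nothing about a complex variety whose normalization is a bijection from an affine space, although such a variety may be very far from Cohen--Macaulay.

In positive characteristic, the Frobenius map turns functions on a finite bijective cover into functions on the base. This observation underlies the theorem of Cowsik and Nori on affine curves \cite{CN78}, and the results of Hartshorne \cite{Har79} and Moh \cite{Moh85} on projective monomial curves. Barile, Morales and Thoma later extended the latter to large classes of simplicial toric varieties \cite{BMT00,BMT02}. The equations obtained in this way depend on the characteristic, and deciding what remains true in characteristic zero is an old problem. Toric varieties have served as its main testing ground. Bresinsky treated monomial curves in $\A^3$ \cite{Bre79a} and Gorenstein monomial curves in $\A^4$ \cite{Bre79b}, while Robbiano and Valla treated arithmetically Cohen--Macaulay monomial curves in $\mathbb P^3$ \cite{RV83}. On the negative side, binomial equations suffice in characteristic zero only for ideal-theoretic complete intersections \cite{BMT02}, and some toric varieties are set-theoretic complete intersections in exactly one characteristic \cite{BL05}.

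We consider the toric varieties which are topologically indistinguishable from affine space. Let us call a polynomial map $f=(f_1,\ldots,f_n):\A^d\to\A^n$ in the variables $t_1,\ldots,t_d$ \emph{cuspidal} if, for each $i$, the integers $e\geq 1$ such that $t_i^e$ occurs among the $f_j$ have greatest common divisor $1$. A monomial map over $\CC$ is cuspidal exactly when it is finite and injective. The images of these monomial maps are the unibranch affine toric varieties with normalization $\A^d$, in their monomial embeddings.

\begin{probintro}\label{prob:main}
In characteristic zero, is the image of a cuspidal monomial map a set-theoretic complete intersection?
\end{probintro}

For $d=1$ this is a question on monomial curves. Our concern is the case $d\geq 2$, where the failure of the Cohen--Macaulay property enters. To our knowledge, the literature does not decide even the simplest example of this failure, the surface $(t^2,t^3,u,tu)$ in $\A^4$. We answer the question in general.

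\begin{thmintro}\label{thmintro:main}
Let $k$ be a commutative ring and let $f:\A^d_k\to\A^n_k$ be a cuspidal polynomial map. Then the image of $f$ is the zero set of $n-d$ polynomials.
\end{thmintro}

For a monomial map we may take $k=\Z$, so that one system of equations works over all fields. The theorem applies to every submonoid of $\mathbb N^d$ with finite complement, with any choice of generators. For instance, let $d\geq2$ and consider the image of
\[
(t,u_1,\ldots,u_{d-1})\longmapsto (t^2,t^3,u_1,\ldots,u_{d-1},tu_1,\ldots,tu_{d-1}).
\]
Over a field, its coordinate ring is spanned by all monomials other than $t$, so the origin is an isolated singularity of depth one. It is nevertheless defined by $d$ equations in $\A^{2d}$.

We obtain Theorem \ref{thmintro:main} from an elimination statement, in which neither monomials nor a base field play any role.

\begin{thmintro}\label{thmintro:elim}
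Let $R$ be a commutative ring, let $p,q\in R$, and let $a,b$ be coprime positive integers. For any $r\geq0$ and $h_1,\ldots,h_r\in R[w]$, the image of
\[
\Spec R[w]/(w^a-p,\;w^b-q,\;h_1,\ldots,h_r)\longrightarrow \Spec R
\]
is the zero set of $r+1$ elements of $R$.
\end{thmintro}

If $R$ has prime characteristic, one takes $q^a-p^b$ and high Frobenius powers of the $h_i$. Here is how we proceed in general. A short induction reduces us to $r=1$. The image $Z$ then lies on a hypersurface $\{g=0\}$, and is defined by one function $h$ on the normalization of that hypersurface. No power $h^m$ descends. Off $Z$, however, $h^m$ is a nowhere vanishing section of a line bundle $M$ obtained by patching along the conductor. Thus $(g,h^m)$ behaves like a pair of equations for $Z$, the second of which is twisted by $M$.

The central step removes this twist. We compose $(g,h^m)$ with a quadratic map, then with the homogenized equations of the normalization, and finally we raise the two components to consecutive powers. The result takes values in a trivial bundle. This requires the hypersurface to have at most double points off $Z$, which we arrange by a preliminary deformation. The construction has poles along $Z$, but it can be performed for all $m$ at once, and so their order is bounded independently of $m$. For large $m$ they are cancelled by the vanishing of $h^m$.

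Section \ref{sec:prelim} collects the facts we need on projective modules and on the deformation. In Section \ref{sec:elim} we derive Theorems \ref{thmintro:main} and \ref{thmintro:elim} from the case $r=1$. The twist is removed in Section \ref{sec:twist}, and the case $r=1$ is proved in Section \ref{sec:two}.

\subsubsection*{Related works}

Other families of toric set-theoretic complete intersections in characteristic zero have been found by gluing semigroups \cite{Tho00} and by projecting cones \cite{Kat05}; see \cite{Kat26} for recent work on curves in $\A^4$. The strategy of thickening a subvariety of codimension two until a determinant becomes trivial, and then invoking Serre's construction, is due to Ferrand \cite{Fer75} and Szpiro, who used it for local complete intersection curves. The relation between subintegral extensions and invertible modules was studied by Roberts and Singh \cite{RS93}. Our equations are not homogeneous, and we make no claim about projective varieties or about general toric varieties with singular normalization.

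\section{Preliminaries}\label{sec:prelim}

All rings are commutative. A \emph{geometric point} of a ring is a homomorphism to an algebraically closed field. An element of a finitely generated projective module is \emph{unimodular} if it vanishes at no geometric point.

\subsection{Projective modules of rank two}

\begin{lem}\label{lem:frames}
Let $E,E'$ be projective modules of rank two over a ring $A$, with a given identification $\det E=\det E'$. Let $L$ be invertible, and let $v:L\to E$ and $v':L\to E'$ be split injections. Then there is an isomorphism $G:E\to E'$ of determinant $1$ with $Gv=v'$. For any ideal $\fc$, every isomorphism over $A/\fc$ with these two properties is the reduction of such a $G$.
\end{lem}

\begin{proof}
Both cokernels are identified with $L'=\det E\otimes L^{-1}$. After choosing splittings, the isomorphisms in question are the matrices $\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ acting on $L\oplus L'$, where $u\in\Hom(L',L)$ is arbitrary.
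\end{proof}

If a ring $O$ is $g$-adically complete, then invertible $O/g$-modules lift to invertible $O$-modules, because idempotent matrices lift. Homomorphisms between reductions of finitely generated projective $O$-modules lift as well, and any lift of an isomorphism is an isomorphism.

The next lemma is a form of Serre's construction \cite{Ser61}.

\begin{lem}\label{lem:serre}
Let $I$ be a prime ideal of height two in a polynomial ring $R_0$ over $\Z$, and let $R=(1+I)^{-1}R_0$. If $IR$ is the radical of an ideal with two generators, then so is $I$.
\end{lem}

\begin{proof}
Let $IR=\sqrt{(f_1,f_2)}$ and put $\mathfrak a=(f_1,f_2)\cap R_0$. Then $\sqrt{\mathfrak a}=I$ and $R_0/\mathfrak a=R/(f_1,f_2)$. Since $R$ is regular, $f_1,f_2$ is a regular sequence. Hence $\mathfrak a$ has projective dimension one, and the Koszul complex gives
\[
\Ext^1_{R_0}(\mathfrak a,R_0)\simeq\Ext^2_R(R/(f_1,f_2),R)\simeq R_0/\mathfrak a.
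\]
A generator defines an extension $0\to R_0\to E\to\mathfrak a\to0$ with $\Ext^1(E,R_0)=0$. As $E$ has projective dimension at most one, it is projective, of rank two. Finitely generated projective modules over $R_0$ are free by the Quillen--Suslin theorem \cite{Qui76,Sus76}, so $\mathfrak a$ has two generators.
\end{proof}

\subsection{Patching along a conductor}\label{subsec:patch}

Let $A\subset B$ be a finite extension, let $\fc$ be an ideal of $B$ contained in $A$, and put $C=A/\fc$. For $\tau\in(B/\fc)^\times$ and $i\in\Z$, set
\begin{equation}\label{eqn:M}
M^i=\{x\in B: (x\bmod\fc)\in\tau^iC\},\qquad M=M^1.
\end{equation}
The following is a special case of Milnor patching \cite[\S2]{Mil71}.

\begin{lem}\label{lem:patch}
The $A$-module $M$ is invertible. Multiplication identifies $M^{\otimes i}$ with $M^i$ and $M^i\otimes_AB$ with $B$. The $C$-module $M^i/\fc M^i$ is free with basis $\tau^i$.
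\end{lem}

\begin{proof}
We have $M^0=A$ and $M^iM^j\subset M^{i+j}$. Lift $\tau$ and $\tau^{-1}$ to $x,x'\in B$, and write $xx'=1-c$ with $c\in\fc$. Then $1=x\cdot x'(1+c)+c\cdot c$ belongs to $M^1M^{-1}$. This gives all the assertions except the last, which follows from $\fc M^i=\fc BM^i=\fc$.
\end{proof}

A geometric point of $B$ thus trivializes the fibre of $M$ at the underlying point of $A$. In particular, the ratio of the values of two elements of $M^i$ at a geometric point of $B$ depends only on the underlying point of $A$.

\subsection{A deformation of the cusp}\label{subsec:cusp}

Fix coprime integers $2\leq a<b$. We use the deformation of $w\mapsto(w^a,w^b)$ by Chebyshev polynomials, which is familiar in singularity theory \cite{GZ74}. Define $D_j\in\Z[w,\varepsilon]$ by $D_j(z+z',zz')=z^j+z'^j$. For $j\geq1$, this polynomial is monic in $w$ and congruent to $w^j$ modulo $\varepsilon$. It is homogeneous of degree $j$ if $\deg w=1$ and $\deg\varepsilon=2$. Put
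\[
P=\Z[p,q,\varepsilon],\qquad U=D_a-p,\qquad V=D_b-q,\qquad B_0=P[w]/(U,V)=\Z[w,\varepsilon].
\]
The domain $B_0$ is finite over $P$. The kernel of $P\to B_0$ is therefore a prime of height one, and we choose a generator $g$ of it. Let $A_0=P/g\subset B_0$, and let $\fc_0$ be the annihilator of $B_0/A_0$ in $A_0$. It is a homogeneous ideal of $B_0$.

\begin{lem}\label{lem:double}
\begin{enumerate}
\item The fibre of $B_0$ at a geometric point of $P$ with $(p,q,\varepsilon)\neq0$ has dimension at most two as a vector space.
\item The ideal $\fc_0$ contains an element $w^{2j}+n_1\varepsilon w^{2j-2}+\cdots+n_j\varepsilon^j$ with $j\geq1$ and $n_i\in\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma$ be the fibre, which we may assume nonzero. If $\varepsilon=0$, then $w$ is a unit of $\Sigma$ and is a Laurent monomial in $p=w^a$ and $q=w^b$, so $\dim\Sigma=1$. If $\varepsilon\neq0$, consider $\Sigma'=\Sigma[z]/(z^2-wz+\varepsilon)$. Since $w=z+\varepsilon/z$, this algebra is generated by $z^{\pm1}$, hence by $z^{\pm a}$ and $z^{\pm b}$. The relations
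\[
z^{2a}-pz^a+\varepsilon^a=0,\qquad z^{2b}-qz^b+\varepsilon^b=0
\]
show that it is spanned by $1,z^a,z^b,z^{a+b}$. So $2\dim\Sigma=\dim\Sigma'\leq4$, which proves (1).

By the first case and Nakayama's lemma, no point of $\Spec B_0$ with $\varepsilon=0$ and $w\neq0$ lies in the zero set of $\fc_0$. Hence $w^{2j}\in\fc_0+(\varepsilon)$ for some $j\geq 1$. Taking homogeneous components gives (2).
\end{proof}

\section{Elimination along a cusp}\label{sec:elim}

Everything rests on the following statement, which is established in Section \ref{sec:two}.

\begin{thm}\label{thm:two}
Theorem \ref{thmintro:elim} holds for $r=1$ and $2\leq a<b$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmintro:elim}]
If $a$ or $b$ equals $1$, we eliminate $w$ by substitution. We may therefore assume $2\leq a<b$. The image is closed, and its formation commutes with base change, so we may also assume $R$ noetherian. A geometric point of $R$ has at most one extension to $R[w]/(w^a-p,w^b-q)$, and it has one exactly when $q^a=p^b$. This settles $r=0$, and $r=1$ is Theorem \ref{thm:two}.

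Let $r\geq2$, let $Z$ be the image in question, and put
\[
Q=R[w]/(w^a-p,\;w^b-q,\;h_1,\ldots,h_{r-2},\;h_{r-1}^a+wh_r).
\]
By induction, the image $Y$ of $\Spec Q$ is the zero set of $r$ elements. The zero set of $h_r$ in $\Spec Q$ is that of $h_1,\ldots,h_r$, and is thus the whole preimage of $Z$.

We claim that the fibre of $Q$ at a geometric point outside $Z$ has dimension at most one. This is clear if $p\neq0$. If $p=0$ and the fibre is nonzero, then $w^a=0$ in it. The polynomials $h_1,\ldots,h_{r-1}$ then vanish at $w=0$, so $h_r$ does not. Thus $h_{r-1}^a=0$ and $h_r$ is a unit in the fibre, and the last relation gives $w=0$. This proves the claim.

By Nakayama's lemma, the cokernel of $R\to Q$ is killed by a power of the ideal $\mathfrak z$ of $Z$. A power of $h_r$ lies in $\mathfrak zQ$, so a higher power is the image of some $f\in R$. Then $Z$ is the zero set of $f$ on $Y$.
\end{proof}

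Theorem \ref{thmintro:main} is the case $r=0$ of the next result.

\begin{cor}\label{cor:images}
Let $k$ be a ring, let $f:\A^d_k\to\A^n_k$ be cuspidal, and let $Y\subset\A^d_k$ be the zero set of $r$ polynomials. Then $f(Y)$ is the zero set of $r+n-d$ polynomials.
\end{cor}

\begin{proof}
Call a map between affine spaces \emph{good} if this conclusion holds for all $Y$. Composites of good maps are good, and graph embeddings are good. By Theorem \ref{thmintro:elim} with $R=k[p,q,y]$, the map $(w,y)\mapsto(w^a,w^b,y)$ is good for coprime $a,b$ and any list of variables $y$.

Next, if $\gcd(e_1,\ldots,e_l)=1$, then $(t,y)\mapsto(t^{e_1},\ldots,t^{e_l},y)$ is good. For $l=1$ it is the identity. For $l\geq2$, put $e=\gcd(e_1,\ldots,e_{l-1})$. The map is the composite of $(t,y)\mapsto(t^e,t^{e_l},y)$ and $(u,v,y)\mapsto(u^{e_1/e},\ldots,u^{e_{l-1}/e},v,y)$, and the latter is good by induction.

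Finally, up to the order of the coordinates, $f$ is obtained by taking the graph of those $f_j$ which are not positive powers of a variable, and then applying a map of the preceding kind to each $t_i$ in turn.
\end{proof}

\begin{rem}
Smoothness of the normalization is not enough. The complex threefold parametrized by $(t^2,u,v,tu,tv)$ has two analytic branches at $(1,0,0,0,0)$, and they meet only along a curve. By Hartshorne's theorem \cite{Har62}, applied to the completed local ring, it is not a set-theoretic complete intersection.
\end{rem}

\section{Removing the twist}\label{sec:twist}

We keep the notation of Section \ref{subsec:cusp} and put $N=2b(2b+1)$. Let $O$ be a $g$-adically complete $P$-algebra in which $g$ is not a zero divisor. Set $A=O/g$ and $B=O[w]/(U,V)$, and assume that $A\to B$ is injective. Let $\fc$, $C$, $\tau$ and $M$ be as in Section \ref{subsec:patch}.

\begin{prop}\label{prop:twist}
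Suppose that there are $\mu,\nu\in C$ with
\begin{equation}\label{eqn:linear}
\tau=1+\mu w,\qquad \tau^{-4b^2-1}\in C^\times\cdot(1-\nu w).
\end{equation}
Let $u_1,\ldots,u_l\in M$. Then there exist $F_1,F_2\in O[S_1,\ldots,S_l]$ such that:
\begin{enumerate}
\item the constant terms of $F_1$ and $F_2$ are $g^N$ and $0$;
\item at every geometric point where $F_1=F_2=0$, one has $g=0$, and $\sum u_jS_j=0$ in the fibre of $M$.
\end{enumerate}
\end{prop}

\begin{proof}
Reductions modulo $\fc$ of elements of $M^i$ will be written in the basis $\tau^i$.

\medskip\noindent\emph{Step 1: a quadratic map.}
Choose $c\in M^{-1}$ and $c'\in M$ with reductions $1$ and $\mu+\nu-1$. Consider the quadratic map
\[
\varphi_0:A\oplus M\to A\oplus M^2,\qquad \varphi_0(X,Y)=\bigl((X+cY)^2,\;Y^2+c'Y(X+cY)\bigr).
\]
On each geometric fibre it vanishes only at the origin. We have $\varphi_0(X,0)=X^2(1,0)$ and $\varphi_0(0,Y)=Y^2v$, where $v=(c^2,1+cc')$ is a unimodular element of $(A\oplus M^2)\otimes M^{-2}$ with reduction $(1,\mu+\nu)$.

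Choose $x_\infty\in M^{-1}$ with reduction $-\mu$, and put $y_\infty=1+wx_\infty$. Modulo $\fc$, this element equals $1-\mu w\tau^{-1}=\tau^{-1}$. Hence $y_\infty\in M^{-1}$, with reduction $1$. The relation
\begin{equation}\label{eqn:infinity}
y_\infty-wx_\infty=1
\end{equation}
shows that $(x_\infty,y_\infty)$ is a unimodular element of $(M\oplus M)\otimes M^{-2}$. By Lemma \ref{lem:frames}, there is an isomorphism $G:A\oplus M^2\to M\oplus M$ with
\[
Gv=(x_\infty,y_\infty),\qquad G\equiv\begin{pmatrix}\nu&-1\\1&0\end{pmatrix}\pmod\fc.
\]
Put $\varphi=G\varphi_0$ and $(x_0,y_0)=G(1,0)$, so that
\[
\varphi(X,0)=X^2(x_0,y_0),\qquad\varphi(0,Y)=Y^2(x_\infty,y_\infty).
\]
The image of $\alpha=y_0-wx_0\in B$ in $B/\fc$ is $\tau(1-\nu w)$. By \eqref{eqn:linear}, $\alpha$ is a unit modulo $\fc$ and belongs to $L=M^{-4b^2}$.

\medskip\noindent\emph{Step 2: the equations of the normalization.}
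Consider the pair of forms of degree $b$
\[
\Psi(x,y)=\bigl(x^bU(y/x),\;x^bV(y/x)\bigr)\in P[x,y]^2.
\]
Over $B_0$ we may write $\Psi=(y-wx)\kappa$, where $\kappa$ is a pair of forms of degree $b-1$. Note that $\Psi(0,y)=(0,y^b)$ and $\kappa(0,y)=(0,y^{b-1})$. Let $\kappa_0=\kappa(x_0,y_0)\in B^2$. Then $\alpha\kappa_0=\Psi(x_0,y_0)$ lies in $E=M^b\oplus M^b$. Dividing by $\alpha$ modulo $\fc$, we find that $\kappa_0\in E\otimes L^{-1}$.

We claim that $\kappa_0$ is unimodular. Otherwise it vanishes at a geometric point of $B$, at which $w$ has some value $w_1$. Since $(x_0,y_0)$ is unimodular, $x_0\neq0$ there. Let $w_2$ be the value of $y_0/x_0$. Then $(w-w_1)(w-w_2)$ divides the specializations of both $U$ and $V$. The fibre of $B$ over the underlying point of $A$ thus has dimension at least two, so this point lies on $\Spec C$. It extends to a geometric point of $B/\fc$ with $w=w_2$. There $\alpha$ vanishes, by the remark after Lemma \ref{lem:patch}. This contradiction proves the claim.

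Since $\det E\otimes L^{-1}=M^N$, we obtain an isomorphism
\[
\theta:E\to L\oplus L',\qquad L'=M^N,
\]
whose inverse is given on $L$ by $\kappa_0$. In particular, $\theta\Psi(x_0,y_0)=(\alpha,0)$.

\medskip\noindent\emph{Step 3: lifting.}
Lift $M$ to an invertible $O$-module $\widehat M$, and let $\widehat L,\widehat L',\widehat E$ be the resulting lifts of $L,L',E$. Lift $c,c',G,\theta$ and the $u_j$ arbitrarily, and denote the lifts by hats. The formula of Step 1 gives a quadratic map $\widehat\varphi$ which again vanishes only at the origin of each fibre. With $(\widehat x_0,\widehat y_0)=\widehat G(1,0)$, we have
\[
\widehat\theta\Psi(\widehat x_0,\widehat y_0)=(\widehat\alpha,g\beta)
\]
for a lift $\widehat\alpha\in\widehat L$ of $\alpha$ and some $\beta\in\widehat L'$.

We claim that $(\widehat\alpha,\beta)$ is unimodular. As $g\in(U,V)P[w]$, there is an identity $gx^j=\rho\cdot\Psi$, where $\rho$ is a pair of forms of degree $j-b$ over $P$. In the domain $B_0[x,y]$ it gives $\rho\cdot\kappa=0$. The linear map
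\[
\rho(\widehat x_0,\widehat y_0)\circ\widehat\theta^{-1}:\widehat L\oplus\widehat L'\to\widehat M^j
\]
therefore vanishes on $\widehat L$ modulo $g$, and we may write it as $(g\rho',\rho'')$. Evaluating at $(\widehat\alpha,g\beta)$ and cancelling $g$, we get
\[
\widehat x_0^{\,j}=\rho'\widehat\alpha+\rho''\beta.
\]
Every maximal ideal of $O$ contains $g$, and so comes from a geometric point of $B$. If $\widehat\alpha$ and $\beta$ both vanished there, so would $x_0$ and $y_0=\alpha+wx_0$, which is impossible.

\medskip\noindent\emph{Step 4: consecutive powers.}
Over $O[S_1,\ldots,S_l]$, define
\[
(\Phi_1,\Phi_2)=\widehat\theta\,\Psi\,\widehat\varphi\Bigl(g,\sum\widehat u_jS_j\Bigr).
\]
Its constant term is $(g^{2b}\widehat\alpha,\,g^{2b+1}\beta)$. Hence $(\Phi_1^{2b+1},\Phi_2^{2b})$ has constant term $g^N(\widehat\alpha^{2b+1},\beta^{2b})$. It takes values in
\[
\widehat L^{2b+1}\oplus(\widehat L')^{2b}=\widehat M^{-2bN}\oplus\widehat M^{2bN},
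\]
which has trivial determinant. By Step 3 and Lemma \ref{lem:frames}, there is an isomorphism from this module to $O^2$ taking $(\widehat\alpha^{2b+1},\beta^{2b})$ to $(1,0)$. Let $(F_1,F_2)$ be the image of $(\Phi_1^{2b+1},\Phi_2^{2b})$. Then (1) holds.

For (2), take a geometric point where $F_1=F_2=0$. Let $Y$ and $(x,y)$ be the values of $\sum\widehat u_jS_j$ and $\widehat\varphi(g,Y)$ there. Then $\Psi(x,y)=0$. Suppose that $(x,y)\neq0$. Then $x\neq0$, and $y/x$ is a common root of $U$ and $V$. Our point of $O$ therefore extends to a point of $B$ with $w=y/x$. It follows that $g=0$, so $(x,y)=Y^2(x_\infty,y_\infty)$ and $y_\infty=wx_\infty$ at that point. This contradicts \eqref{eqn:infinity}. Thus $(x,y)=0$, and hence $g=Y=0$.
\end{proof}

\section{The two equations}\label{sec:two}

We now prove Theorem \ref{thm:two}. After reducing $h_1$ modulo $w^a-p$, it suffices by base change to treat the universal case
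\[
R_0=\Z[p,q,\gamma_0,\ldots,\gamma_{a-1}],\qquad h=\gamma_0+\gamma_1w+\cdots+\gamma_{a-1}w^{a-1}.
\]
Let $J=(w^a-p,w^b-q,h)\subset R_0[w]$ and $I=J\cap R_0$. The ring $R_0[w]/J=\Z[w,\gamma_1,\ldots,\gamma_{a-1}]$ is finite over $R_0$. Hence $I$ is a prime of height two, and its zero set is the image that we have to define. Put $R=(1+I)^{-1}R_0$, and write $I$ and $J$ also for the extended ideals. Then $I$ lies in the Jacobson radical of $R$. By Lemma \ref{lem:serre}, it is enough to find $f_1,f_2\in R$ with $\sqrt{(f_1,f_2)}=I$.

\subsection{The deformed hypersurface}

Let $\eta$ be the norm of $h$ for the free extension $R_0\subset R_0[w]/(w^a-p)$. Then $\eta\in I$. Moreover, $\eta$ is monic of degree $a$ in $\gamma_0$, and $\eta\equiv\gamma_0^a$ modulo $p$. We make $R$ a $P$-algebra by sending $\varepsilon$ to $\eta^4$. Since $\eta$ is monic in $\gamma_0$, the ring $R_0$ is free over $P[\gamma_1,\ldots,\gamma_{a-1}]$, so $R$ is flat over $P$. Consequently $g$ is not a zero divisor in $R$, the map
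\[
\overline A=R/g\longrightarrow\overline B=R[w]/(U,V)
\]
is injective, and $\varepsilon$ is not a zero divisor in $\overline B$ or in any $R/g^K$.

\begin{lem}\label{lem:same}
We have $J=(U,V,h)$. In particular, $g\in I$ and $I\overline B\subset h\overline B$. Some power of $h$ lies in $I\overline B$.
\end{lem}

\begin{proof}
Put $J_1=(U,V,h)$. The given generators of $J$ and $J_1$ agree modulo $\varepsilon$, and $\varepsilon\in IJ$. Hence $J_1\subset J\subset J_1+IJ$. The $R$-module $J/J_1$ is finite, so it vanishes by Nakayama's lemma. At a geometric point of $\overline B/I\overline B$, we have $w^a=p$ and $w^b=q$. These equations determine $w$, and the underlying point of $R/I$ extends to $R[w]/J$. So $h$ vanishes there.
\end{proof}

For $K\geq1$, the lemma provides a finite surjection
\[
\Spec\overline B[1/h]\longrightarrow\Spec(R/g^K)\setminus\Spec(R/I).
\]
By Chevalley's theorem \cite[6.7.1]{EGA2}, the target is affine. Let $O_K$ be its ring of functions. It contains $R/g^K$, and each of its elements is multiplied into $R/g^K$ by a power of $I$. Put
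\[
A=O_1,\qquad B=A[w]/(U,V)=\overline B[1/h].
\]
Both $A$ and $\overline B$ are subrings of $B$. Let $\fc\subset A$ be the annihilator of $B/A$, and let $C=A/\fc$. Then $\fc$ is an ideal of $B$ containing the image of $\fc_0$.

\begin{lem}\label{lem:bounded}
The element $\eta$ is a unit of $C$. With $\xi=w/\eta^2\in B/\fc$, there is a finite $R$-subalgebra $\Lambda\subset C$ such that $\Lambda[\xi]=\Lambda\oplus\Lambda\xi$, and the image of $h$ in $B/\fc$ lies in $C^\times\cdot(1+\eta\Lambda[\xi])$.
\end{lem}

\begin{proof}
Where $p=q=\varepsilon=0$, we also have $\gamma_0=0$, so such a point lies on $\Spec R/I$. Thus $p,q,\varepsilon$ generate the unit ideal of $A$. Lemma \ref{lem:double}(1) and Nakayama's lemma give $B=A+Aw$. It follows that $B/A\simeq C$, and that $B/\fc$ is free over $C$ with basis $1,w$.

If $\varepsilon$ vanished at a geometric point of $B/\fc$, then $w$ would vanish by Lemma \ref{lem:double}(2), and so would $p$ and $q$. Hence $\eta$ is a unit of $C$. Since $\xi^2=w^2/\varepsilon$, the same lemma shows that $\xi$ is integral over $\Z$. So are its conjugate in the quadratic $C$-algebra $B/\fc$, its trace and its norm. Let $\Lambda$ be the $R$-subalgebra of $C$ generated by this trace and this norm. It is finite over $R$, and $\Lambda[\xi]=\Lambda\oplus\Lambda\xi$ contains the image of $\overline B$.

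As $\eta\in h\overline B$, we have in $B/\fc$
\[
h-\gamma_0\in w\Lambda[\xi]\subset\eta^2\Lambda[\xi]\subset h\eta\Lambda[\xi].
\]
Now $\eta$ lies in the Jacobson radical of the finite $R$-algebra $\Lambda[\xi]$, so $1+\eta\Lambda[\xi]$ is a group. Therefore $h\in\gamma_0(1+\eta\Lambda[\xi])$. Finally, $\gamma_0$ is a unit of $C$, because $h$ is a unit of $B$.
\end{proof}

Every element of $1+\eta\Lambda[\xi]$ has the form
\begin{equation}\label{eqn:normalform}
(1+\eta\lambda')(1+\eta\lambda\xi),\qquad\lambda,\lambda'\in\Lambda,
\end{equation}
and the first factor is a unit of $\Lambda$. For each $m\geq1$ we can thus choose $\lambda_m\in\Lambda$ with
\begin{equation}\label{eqn:powers}
(h^m\bmod\fc)\in C^\times\cdot(1+\eta\lambda_m\xi).
\end{equation}
What matters is that all the $\lambda_m$ lie in a single finite $R$-module.

\subsection{One construction for all exponents}

Choose generators $\omega_1,\ldots,\omega_s$ of the $R$-module $\Lambda$. Let $R'$ be the localization of $R[T_1,\ldots,T_s]$ at $1+IR[T_1,\ldots,T_s]$. We indicate base change along the flat map $R\to R'$ by a prime. Thus $O'_K$ is the ring of functions on $\Spec(R'/g^K)\setminus\Spec(R'/IR')$. Set
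\[
\tau=1+\eta\Bigl(\sum T_i\omega_i\Bigr)\xi\in B'/\fc'.
\]
Since $\eta$ lies in the Jacobson radical of $R'$, the set $1+\eta\Lambda'[\xi]$ is again a group whose elements have the form \eqref{eqn:normalform}. Hence $\tau$ is a unit and satisfies \eqref{eqn:linear} for suitable $\mu,\nu\in C'$. Let $M\subset B'$ be the corresponding invertible $A'$-module. Choose $u_j\in M$ and $u_j^*\in M^{-1}$, for $1\leq j\leq l$, with $\sum u_ju_j^*=1$.

Put $O=\varprojlim_KO'_K$. The transition maps are surjective, and the sequences
\[
0\to O'_K\xrightarrow{\;g^i\;}O'_{K+i}\to O'_i\to0
\]
are exact. Passing to the limit, we see that $g$ is not a zero divisor in $O$ and that $O/g^i=O'_i$. In particular, $O$ is $g$-adically complete, $O/g=A'$ and $O[w]/(U,V)=B'$. Proposition \ref{prop:twist} now provides $F_1,F_2\in O[S_1,\ldots,S_l]$. By its second assertion, there is an identity
\begin{equation}\label{eqn:bezout}
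g^e=G_1F_1+G_2F_2,\qquad G_1,G_2\in O[S_1,\ldots,S_l].
\end{equation}
Fix $K=e+N$. Then fix $\ell\geq0$ such that $I^\ell$ multiplies the images in $O'_K$ of all the coefficients of $F_1,F_2,G_1,G_2$ into $R'/g^K$. None of these choices involves an exponent $m$.

\subsection{Specialization}

For $m\geq1$, write $\lambda_m$ as an $R$-linear combination of the $\omega_i$. Sending the $T_i$ to its coefficients defines a homomorphism of $R$-algebras $\sigma_m:R'\to R$, since $1+I\subset R^\times$. We also write $\sigma_m$ for the induced maps $O'_K\to O_K$ and $B'\to B$. By \eqref{eqn:powers}, we have $h^m\in C^\times\sigma_m(\tau)$ modulo $\fc$.

\begin{lem}\label{lem:small}
For $m$ sufficiently large, the elements $h^m\sigma_m(u_j^*)$ of $B$ lie in $I^{2\ell+1}\overline A$.
\end{lem}

\begin{proof}
Their classes modulo $\fc$ lie in $C$, so they belong to $A$. Choose $m_0$ with $h^{m_0}u_j^*\in\overline B'$ for all $j$. Then they also belong to $h^{m-m_0}\overline B$. The $R$-module $H=A\cap\overline B$ is finite, so $I^iH\subset\overline A$ for some $i$. A power of $h$ lies in $I\overline B$ by Lemma \ref{lem:same}. For large $m$, the Artin--Rees lemma therefore gives
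\[
H\cap h^{m-m_0}\overline B\subset I^{2\ell+1+i}H\subset I^{2\ell+1}\overline A.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Fix such an $m$, and lift $h^m\sigma_m(u_j^*)$ to $s_j\in I^{2\ell+1}\subset R$. Then
\begin{equation}\label{eqn:unit}
\sum\sigma_m(u_j)s_j=h^m\quad\text{in }B.
\end{equation}
Let $\sigma:O[S_1,\ldots,S_l]\to O_K$ be given by $O\to O'_K\xrightarrow{\sigma_m}O_K$ and $S_j\mapsto s_j$. By the choice of $\ell$, it sends each nonconstant term of $F_1$ and $F_2$ into $I^{\ell+1}(R/g^K)$. By Proposition \ref{prop:twist}(1), we may lift $\sigma(F_1)$ and $\sigma(F_2)$ to elements
\[
f_1\in g^N+I^{\ell+1},\qquad f_2\in I^{\ell+1}
\]
of $R$. Both lie in $I$, because $g$ does.

We also have $I^\ell\sigma(G_i)\subset R/g^K$. Applying $\sigma$ to \eqref{eqn:bezout} and multiplying by $I^\ell$, we obtain
\[
I^\ell g^e\subset(f_1,f_2,g^{e+N})\subset(f_1,f_2)+I^{\ell+1}g^e.
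\]
Nakayama's lemma yields $I^\ell g^e\subset(f_1,f_2)$.

Suppose that some prime of $R$ contains $f_1$ and $f_2$ but not $I$. It then contains $g$, so it is a point of $\Spec A$, and it comes from a geometric point of $B$. Composing with $\sigma$ gives a geometric point of $O[S_1,\ldots,S_l]$ at which $F_1=F_2=0$. By Proposition \ref{prop:twist}(2), the left-hand side of \eqref{eqn:unit} vanishes at our point of $B$. This is impossible, since $h$ is a unit of $B$. Hence $\sqrt{(f_1,f_2)}=I$, and Lemma \ref{lem:serre} completes the proof.
\end{proof}

{\footnotesize
\raggedright
\begin{thebibliography}{BMT02}

\bibitem[BL05]{BL05}
M.~Barile and G.~Lyubeznik.
\newblock Set-theoretic complete intersections in characteristic $p$.
\newblock {\em Proc. Amer. Math. Soc.}, 133:3199--3209, 2005.

\bibitem[BMT00]{BMT00}
M.~Barile, M.~Morales, and A.~Thoma.
\newblock On simplicial toric varieties which are set-theoretic complete intersections.
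\newblock {\em J. Algebra}, 226:880--892, 2000.

\bibitem[BMT02]{BMT02}
M.~Barile, M.~Morales, and A.~Thoma.
\newblock Set-theoretic complete intersections on binomials.
\newblock {\em Proc. Amer. Math. Soc.}, 130:1893--1903, 2002.

\bibitem[Bre79a]{Bre79a}
H.~Bresinsky.
\newblock Monomial space curves in $\A^3$ as set-theoretic complete intersections.
\newblock {\em Proc. Amer. Math. Soc.}, 75:23--24, 1979.

\bibitem[Bre79b]{Bre79b}
H.~Bresinsky.
\newblock Monomial Gorenstein curves in $\A^4$ as set-theoretic complete intersections.
\newblock {\em Manuscripta Math.}, 27:353--358, 1979.

\bibitem[CN78]{CN78}
R.~C. Cowsik and M.~V. Nori.
\newblock Affine curves in characteristic $p$ are set theoretic complete intersections.
\newblock {\em Invent. Math.}, 45:111--114, 1978.

\bibitem[Fer75]{Fer75}
D.~Ferrand.
\newblock Courbes gauches et fibr\'es de rang $2$.
\newblock {\em C. R. Acad. Sci. Paris S\'er. A-B}, 281:A345--A347, 1975.

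\bibitem[Gro61]{EGA2}
A.~Grothendieck.
\newblock \'El\'ements de g\'eom\'etrie alg\'ebrique II.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 8, 1961.

\bibitem[GZ74]{GZ74}
S.~M. Gusein-Zade.
\newblock Intersection matrices for certain singularities of functions of two variables.
\newblock {\em Funct. Anal. Appl.}, 8:10--13, 1974.

\bibitem[Har62]{Har62}
R.~Hartshorne.
\newblock Complete intersections and connectedness.
\newblock {\em Amer. J. Math.}, 84:497--508, 1962.

\bibitem[Har79]{Har79}
R.~Hartshorne.
\newblock Complete intersections in characteristic $p>0$.
\newblock {\em Amer. J. Math.}, 101:380--383, 1979.

\bibitem[Kat05]{Kat05}
A.~Katsabekis.
\newblock Projections of cones and the arithmetical rank of toric varieties.
\newblock {\em J. Pure Appl. Algebra}, 199:133--147, 2005.

\bibitem[Kat26]{Kat26}
A.~Katsabekis.
\newblock Admissible bases and generic lattice ideals.
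\newblock arXiv:2607.18697, 2026.

\bibitem[Lyu89]{Lyu89}
G.~Lyubeznik.
\newblock A survey of problems and results on the number of defining equations.
\newblock In {\em Commutative algebra (Berkeley, 1987)}, pages 375--390. Springer, 1989.

\bibitem[Mil71]{Mil71}
J.~Milnor.
\newblock {\em Introduction to algebraic $K$-theory}, volume~72 of {\em Ann. of Math. Studies}.
\newblock Princeton University Press, 1971.

\bibitem[Moh85]{Moh85}
T.~T. Moh.
\newblock Set-theoretic complete intersections.
\newblock {\em Proc. Amer. Math. Soc.}, 94:217--220, 1985.

\bibitem[Qui76]{Qui76}
D.~Quillen.
\newblock Projective modules over polynomial rings.
\newblock {\em Invent. Math.}, 36:167--171, 1976.

\bibitem[RS93]{RS93}
L.~G. Roberts and B.~Singh.
\newblock Subintegrality, invertible modules and the Picard group.
\newblock {\em Compositio Math.}, 85:249--279, 1993.

\bibitem[RV83]{RV83}
L.~Robbiano and G.~Valla.
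\newblock Some curves in $\mathbb P^3$ are set-theoretic complete intersections.
\newblock In {\em Algebraic geometry---open problems (Ravello, 1982)}, volume 997 of {\em Lecture Notes in Math.}, pages 391--399. Springer, 1983.

\bibitem[Ser61]{Ser61}
J.-P. Serre.
\newblock Sur les modules projectifs.
\newblock {\em S\'eminaire Dubreil--Pisot}, 14, expos\'e 2, 1960/61.

\bibitem[Sus76]{Sus76}
A.~A. Suslin.
\newblock Projective modules over polynomial rings are free.
\newblock {\em Dokl. Akad. Nauk SSSR}, 229:1063--1066, 1976.

\bibitem[Tho00]{Tho00}
A.~Thoma.
\newblock Construction of set theoretic complete intersections via semigroup gluing.
\newblock {\em Beitr\"age Algebra Geom.}, 41:195--198, 2000.

\end{thebibliography}
}

\end{document}
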